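# Stable Riesz configurations on the sphere are uniform down to the microscopic scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$ and $-2<s<d$. We prove that every stable critical point of the $N$-point Riesz $s$-energy on $S^d$ has separation and covering radius of the optimal order $N^{-1/d}$. It is also equidistributed at all larger scales, and its energy is within $O(N^{1+s/d})$ of the minimum. For $s\ge0$, the gradient flow converges to such a configuration from almost every initial state. Applied to global minimizers, this settles the separation problem for $s<d-2$. We also prove Korevaar's conjectured bound $O(N^{-1/d})$ for the spherical cap discrepancy of Fekete points.

## 1. Introduction

Let $S=S^d\subset\mathbb R^{d+1}$, $d\ge2$, with uniform probability measure $\sigma$. For $-2<s<d$ put $K(r)=r^{-s}/s$, or $K(r)=-\log r$ if $s=0$. The energy of a set $X=\{x_1,\dots,x_N\}\subset S$ of $N\ge2$ distinct points is
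$$E(X)=\sum_{i\ne j}K(|x_i-x_j|).$$
For $d=2$, the case $s=1$ is Thomson's problem, and $s=0$ is the energy in Smale's seventh problem.

Call $X$ **stable** if the gradient of $E$ on $S^N$ vanishes at $X$ and the Hessian is positive semidefinite. Every local minimizer is stable. Global minimizers exist also for $s<0$: moving two coincident points by $\pm h$ gains $ch^{|s|}$ and costs $O(h^2)$, so a minimizer over $S^N$ has distinct points.

Hardin, Saff, Shu and Tadmor [HSST] asked whether repelling particles, moving by gradient descent, become nearly uniform and nearly optimal. They proved this on closed curves for $s>1$, using the ordering of the particles. In higher dimensions there is no ordering, and the flow can stop at any local minimum. One therefore has to understand all stable configurations.

### Previous results

The known results on the sphere concern global minimizers; see [BHS] for background.

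* **Separation.** The bound $|x_i-x_j|\ge cN^{-1/d}$ is known for $d-2\le s<d$ [Da, RSZ, KSS, DS, BDS]. For $0\le s<d-2$ it is recorded as open in [MM] and, in 2026, in [BKMS]. The best bound there is $cN^{-1/(s+2)}$; see [DM, MM].
* **Discrepancy.** For Fekete points ($s=d-1$), Korevaar [Ko] conjectured the bound $O(N^{-1/d})$, and Götz [Gö] proved $O(N^{-1/d}\log N)$. For other $s\in[0,d)$ the best bounds are due to Brauchart, Wolff, and Marzo and Mas (see [MM]). They have the form $N^{-\gamma/d}$ with $\gamma<\min(1,d-s)$.
* **Local laws.** In Euclidean space there are local laws in the range $d-2\le s<d$, for minimizers or for Gibbs measures [RS, PR, AS, PS]. They rest on energy comparisons that are unavailable for local minimizers.

I know of no earlier equidistribution theorem for arbitrary stable configurations of these energies.

### Results

Constants depend only on $d$ and $s$. Fix an even integer $m>4d-2s$.

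**Theorem 1.** Let $d\ge2$ and $-2<s<d$. Every stable configuration $X$ has the following properties.

**(a)** $|x_i-x_j|\ge cN^{-1/d}$ for $i\ne j$, and every point of $S$ is within $CN^{-1/d}$ of $X$.

**(b)** Let $N^{-1/d}\le L\le1$. If $\phi$ is smooth, is supported in a cap of radius $2L$, and satisfies $|\nabla^k\phi|\le L^{-k}$ for $0\le k\le m$, then
$$\Big|\sum_i\phi(x_i)-N\int\phi\,d\sigma\Big|\le C(NL^d)^{s/d}.$$

**(c)** $E(X)\le\min E+CN^{1+s/d}$.

**(d)** For every cap $B$, with $n=N\sigma(B)+2$,
$$|\#(X\cap B)-N\sigma(B)|\le C\begin{cases}n^{1-1/d},&s<d-1,\\ n^{1-1/d}\log n,&s=d-1,\\ n^{s/d},&s>d-1.\end{cases}$$

**Theorem 2.** Let $0<s<d$, let $\varepsilon=\min(1,d-s)/8$, and let $X$ be a global minimizer. Then (b) holds with exponent $(s-\varepsilon)/d$. If $s<d-8/9$, and in particular for Fekete points,
$$\sup_{\text{caps }B}\Big|\frac{\#(X\cap B)}N-\sigma(B)\Big|\le CN^{-1/d}.$$

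**Corollary 3.** Let $0\le s<d$. For every $N$ and almost every initial configuration, the gradient flow of $E$ converges to a configuration satisfying (a)–(d).

Equally spaced points on a great circle form a critical point. So neither "stable" nor "almost" can be dropped. We do not treat $s\ge d$, and we do not estimate the convergence time.

### Method

We average the second variation over a rough, random, divergence-free vector field. For every $t\in(s,s+2)$ this gives the exact inequality
$$\sum_{i\ne j}H_t(|x_i-x_j|)\le0,\qquad H_t(r)=(d-t)r^{-t}-\frac{2d-t}4r^{2-t}.\tag{1}$$
Thus stability controls an energy *more singular* than $E$. A localized form of (1) bounds local energy by the square of the density fluctuations. Force balance bounds the fluctuations by the local energy. The resulting quadratic inequality propagates from scale $1$ down to scale $N^{-1/d}$.

The gain from a rough incompressible field is analogous to anomalous regularization in Kraichnan's model [CM, GGM]. Our use of force balance is a zero-temperature form of the transport method, and Section 6 adapts the idea of controlling anisotropy by energy comparison; see [LS] for both. Induction on scales is used in [AS, PS]. The kernel splitting in Lemma 5 follows [HRS].

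## 2. Multiscale estimates

Fix $t$ with $\max(s,0)<t<\min(s+2,d)$, and put
$$a=d-s,\qquad b=d-t\in(0,a),\qquad \xi=s+2-t\in(0,2).$$
Note that $m>2a+2d$. Write $r=|x-y|$, and let $B(o,\lambda)$ be the closed cap of chordal radius $\lambda$.

A *scale* is a number in $\{1,\frac12,\frac14,\dots\}$. From now on $\lambda,L,R$ denote scales, and $\eta$ is the scale with $\eta\le N^{-1/d}<2\eta$. Set
$$\mu=\frac1N\sum_i\delta_{x_i},\qquad \nu=\mu-\sigma,\qquad \langle F\rangle=\iint_{x\ne y}F(x,y)\,d\nu(x)\,d\nu(y).$$
The notation $F=\mathcal O(Ar^{-u})$ includes derivatives: it means $|\nabla^kF|\lesssim Ar^{-u-k}$ for $k\le2m$.

For each $\lambda$ choose a maximal $\lambda$-separated set $\mathcal N_\lambda\subset S$. Choose a partition of unity $(\zeta_{\lambda,z})_{z\in\mathcal N_\lambda}$, with $\zeta_{\lambda,z}$ supported in $B(z,2\lambda)$ and $|\nabla^k\zeta_{\lambda,z}|\le C_k\lambda^{-k}$. Define
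$$w_\lambda(z)=\lambda^{-d}\sup_\phi\Big|\int\phi\,d\nu\Big|,\qquad W_\lambda=\max_{z\in\mathcal N_\lambda}w_\lambda(z).$$
The supremum is over smooth $\phi$ supported in $B(z,2\lambda)$ with $|\nabla^k\phi|\le\lambda^{-k}$ for $k\le m$.

By the partition of unity, $|\int\phi\,d\nu|\lesssim\lambda^dW_\lambda$ whenever $\phi$ has these derivative bounds and is supported in a cap of radius $O(\lambda)$. In particular,
$$W_{\lambda/2}\lesssim W_\lambda,\qquad \mu(B(o,\lambda))\lesssim\lambda^d(1+W_\lambda).\tag{2}$$

For $\eta\le\lambda\le L$, we measure mean square fluctuations and close pairs by
$$q_\lambda(L)=\sup_o\Big(\frac\lambda L\Big)^d\sum_{z\in\mathcal N_\lambda\cap B(o,L)}w_\lambda(z)^2,$$
$$p(L)=\sup_o\Big(\frac\eta L\Big)^d\sum_{x_i\in B(o,L)}\ \sum_{j:\,0<|x_i-x_j|\le2\eta}\Big(\frac\eta{|x_i-x_j|}\Big)^t.$$
Covering large caps by small ones gives, for $L\le R$,
$$q_\lambda(R)\lesssim q_\lambda(L),\qquad p(R)\lesssim p(L),\qquad (\lambda/L)^dW_\lambda^2\le q_\lambda(L)\lesssim W_\lambda^2.\tag{3}$$
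Finally, put
$$e(L)=\max\Big\{(\eta/L)^bp(L),\ \max_{\eta\le\lambda\le L}(\lambda/L)^bq_\lambda(L)\Big\},$$
$$M(L)=\max_{R\ge L}(R/L)^aW_R,\qquad Y(L)=(\eta/L)^b+M(L)^2.$$
All these quantities are finite, and $(\eta/L)^b(1+M(L))\lesssim Y(L)$.

Suppose $|\nabla_x^i\nabla_y^kF|\le A\lambda^{-i}\lambda'^{-k}$ for $i,k\le m$. Applying the definition of $w$ in each variable gives
$$\Big|\iint\zeta_{\lambda,z}(x)\zeta_{\lambda',z'}(y)F\,d\nu\,d\nu\Big|\lesssim A\lambda^d\lambda'^d\,w_\lambda(z)w_{\lambda'}(z').\tag{4}$$

Fix a smooth nonincreasing $\vartheta$, equal to $1$ on $[0,2]$ and to $0$ on $[4,\infty)$. We decompose kernels as
$$F=F\vartheta(2r/\eta)+\sum_{\eta\le\lambda\le1}F_\lambda,\qquad F_\lambda=F\,[\vartheta(r/\lambda)-\vartheta(2r/\lambda)].\tag{5}$$
The first term is supported in $r\le2\eta$, and $F_\lambda$ is supported in $\lambda\le r\le4\lambda$.

The next two lemmas hold for every configuration.

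**Lemma 4.** Let $L\ge\eta$ and $u\le t$. Let $F$ be symmetric, smooth off the diagonal, and zero unless $x$ or $y$ lies in $B(o,4L)$. Suppose that $F=\mathcal O((r/L)^{-u})$ for $r\le32L$, and that
$$|\nabla_x^i\nabla_y^kF|\lesssim(r/L)^{-s-1}L^{-i}r^{-k}\qquad(i,k\le m)$$
for $x\in B(o,4L)$ and $r\ge16L$. Then
$$\frac{|\langle F\rangle|}{L^{2d}}\lesssim\sum_{\eta\le\lambda\le L}\Big(\frac\lambda L\Big)^{d-u}q_\lambda(L)+\Big(\frac\eta L\Big)^{d-u}\big(1+W_L+p(L)\big)+M(L)^2.$$

*Proof.* Use (5). For $\lambda\le8L$, apply (4) at scale $\lambda$ in both variables. Each $z$ interacts with boundedly many $z'$, and all relevant $z,z'$ lie within $O(L)$ of $o$. Hence $|\langle F_\lambda\rangle|\lesssim(\lambda/L)^{-u}\lambda^dL^dq_\lambda(L)$ for $\lambda\le L$, and $|\langle F_\lambda\rangle|\lesssim L^{2d}M(L)^2$ for $L<\lambda\le8L$.

For $\lambda\ge16L$, exactly one variable lies in $B(o,4L)$ on the support of $F_\lambda$. Use scale $L$ in that variable and scale $\lambda$ in the other. This gives the summable bound
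$$|\langle F_\lambda\rangle|\lesssim(\lambda/L)^{-s-1}L^d\lambda^dW_LW_\lambda\le L^{2d}(L/\lambda)M(L)^2.$$

For the first term of (5), expand $\nu=\mu-\sigma$ and take absolute values. Since $u\le t$, the particle pairs contribute $O(L^{u+d}\eta^{d-u}p(L))$. By (2), the other terms contribute $O(L^{u+d}\eta^{d-u}(1+W_L))$. ∎

Let $\chi_o(x)=\chi(|x-o|/L)$, where $0\le\chi\le1$ is a fixed smooth function equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$.

**Lemma 5.** For $L\ge\eta$,
$$c\,e(L)\le L^{t-2d}\sup_o\langle\chi_o(x)\chi_o(y)r^{-t}\rangle+CY(L).$$

*Proof.* Split
$$r^{-t}=\frac1{\Gamma(t)}\int_0^\infty\rho^{-t-1}e^{-r/\rho}\,d\rho=k_-(r)+k_+(r)$$
into the parts $\rho<\eta$ and $\rho>\eta$. Then $k_+(0)\lesssim\eta^{-t}$, $k_-\ge0$, and $\int k_-\,d\sigma(y)\lesssim\eta^b$. With $\omega=\chi_o\nu$, it follows from (2) that
$$\langle\chi_o\chi_or^{-t}\rangle\ge\iint k_+\,d\omega\,d\omega+\frac1{N^2}\sum_{i\ne j}\chi_o(x_i)\chi_o(x_j)k_-(|x_i-x_j|)-C\eta^bL^d(1+W_L).\tag{6}$$
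The double integral here includes the diagonal. Since $k_-\gtrsim r^{-t}$ for $r\le2\eta$, the pair sum times $L^{t-2d}$ controls $(\eta/L)^b$ times the expression defining $p(L)$ at $o$.

On $\mathbb R^{d+1}$, the Fourier transform of $e^{-|x|/\rho}$ is $c\rho^{d+1}(1+\rho^2|\theta|^2)^{-(d+2)/2}>0$. For $z\in\mathcal N_\lambda\cap B(o,L)$ take test functions $\phi_z$ as in the definition of $w_\lambda(z)$. Extend them to $\mathbb R^{d+1}$ as $\phi_z(x/|x|)\,\vartheta(8\,||x|-1|/\lambda)$. Their supports have bounded overlap, so $g=\sum c_z\phi_z$ satisfies
$$\int(1+\lambda^2|\theta|^2)^m|\hat g|^2\,d\theta\lesssim\lambda^{d+1}\sum c_z^2.$$
Also $\int g\,d\omega=\int g\,d\nu$. Apply Cauchy–Schwarz in Fourier space and optimize over $c_z$ and $\phi_z$. This gives
$$\lambda^{2d}\sum_zw_\lambda(z)^2\lesssim\iint e^{-r/\rho}\,d\omega\,d\omega\qquad(\lambda\le\rho\le2\lambda).$$
So the first term on the right of (6) is at least $c\lambda^{2d-t}\sum_zw_\lambda(z)^2$ for each $\lambda\in[\eta,L]$. Multiply (6) by $L^{t-2d}$ and take suprema. ∎

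## 3. Consequences of stability

For a smooth tangent field $v$, let $\mathcal L_v=v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$. Let $\mathcal Kf(x)=\int K(r)f(y)\,d\sigma(y)$. For every $x\in S$,
$$\int\mathcal L_vK\,d\sigma(y)=-\mathcal K(\operatorname{div}v)(x),\qquad \int\mathcal L_v^2K\,d\sigma(y)=0\ \text{ if }\operatorname{div}v=0.\tag{7}$$
For the smooth kernel $K(\sqrt{r^2+h})$, these identities follow from rotation invariance and integration by parts. Since $\mathcal L_vr^2$ and $\mathcal L_v^2r^2$ are $O(r^2)$, the integrands on the left are $O(r^{-s})$ uniformly in $h$. So we may let $h\downarrow0$.

Differentiating $E$ along the flow of $v$, a stable configuration satisfies
$$\sum_{i\ne j}\mathcal L_vK(x_i,x_j)=0,\qquad \sum_{i\ne j}\mathcal L_v^2K(x_i,x_j)\ge0.\tag{8}$$
From now on $X$ is stable.

### 3.1. The test fields

Let $f\in C^\infty(\mathbb R^{d+1})$. For each increasing triple $\iota$ of coordinate indices, define $v_\iota$ by letting $v_\iota(x)\cdot\alpha$ be the $\iota$-th coordinate of $x\wedge\nabla f(x)\wedge\alpha$. Thus $v_\iota$ is $x\times\nabla f$ in those three coordinates. It is divergence-free in $\mathbb R^{d+1}$ and tangent to all spheres about $0$, so it is divergence-free on $S$.

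For a symmetric kernel $\mathcal C(x,y)$ on $\mathbb R^{d+1}$, define a matrix $Q(x,y)$ by
$$\alpha^TQ(x,y)\alpha'=\sum_{i,k}\partial_{x_i}\partial_{y_k}\mathcal C\ (x\wedge\mathbf e_i\wedge\alpha)\cdot(y\wedge\mathbf e_k\wedge\alpha'),$$
where $(\mathbf e_i)$ is the standard basis. Let $\beta(x)$ be the Euclidean divergence of the matrix field $x\mapsto Q(x,x)$. Regarding $K$ as a function of $x-y\in\mathbb R^{d+1}$, put
$$G[\mathcal C]=-\big(Q(x,x)+Q(y,y)-Q(x,y)-Q(y,x)\big):\nabla^2K-\big(\beta(x)-\beta(y)\big)\cdot\nabla K.\tag{9}$$
This is linear in $\mathcal C$.

If $\mathcal C=f(x)f(y)$, then $Q=\sum_\iota v_\iota(x)\otimes v_\iota(y)$ and $\beta=\sum_\iota(v_\iota\cdot\nabla)v_\iota$. Hence $G[\mathcal C]=-\sum_\iota\mathcal L_{v_\iota}^2K$. By (7) and (8),
$$\langle G[\mathcal C]\rangle=N^{-2}\sum_{i\ne j}G[\mathcal C](x_i,x_j)\le0\qquad\text{for }\mathcal C=f(x)f(y).\tag{10}$$

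Now take $\mathcal C=r^{2+\xi}$. Then $Q(x,x)=0$, so $G=2Q(x,y):\nabla^2K$. With $\hat r=(x-y)/r$,
$$\nabla_x\nabla_y\mathcal C=-(2+\xi)r^\xi(\mathrm{Id}+\xi\,\hat r\otimes\hat r),\qquad \nabla^2K=-r^{-s-2}(\mathrm{Id}-(s+2)\,\hat r\otimes\hat r).$$
For $k$-vectors $\alpha,\alpha'$ one has $\sum_i(\alpha\wedge\mathbf e_i)\cdot(\alpha'\wedge\mathbf e_i)=(d+1-k)\,\alpha\cdot\alpha'$. For $x,y\in S$, the contractions are therefore as follows.

* The two identity matrices give $d(d-1)\,x\cdot y=d(d-1)(1-r^2/2)$.
* One identity matrix and one $\hat r\otimes\hat r$ give $(d-1)(x\wedge\hat r)\cdot(y\wedge\hat r)=(d-1)(1-r^2/4)$.
* Two factors $\hat r\otimes\hat r$ give $0$.

Since $\xi-s-2=-t$, we obtain
$$G[r^{2+\xi}]=2(2+\xi)(d-1)H_t(r).\tag{11}$$

By scaling, there is $c_\xi>0$ such that, for $h\in\mathbb R^{d+1}$,
$$|h|^{2+\xi}=c_\xi\int_{\mathbb R^{d+1}}\Big(\cos(\theta\cdot h)-1+\tfrac12(\theta\cdot h)^2\Big)\frac{d\theta}{|\theta|^{d+3+\xi}}.\tag{12}$$
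This may be differentiated twice under the integral sign. Put $h=x-y$, and note that the integrand has $Q(x,x)=0$. The cosine is a sum of two kernels of the form $f(x)f(y)$. The polynomial part has the same mixed derivatives as $-(\theta\cdot x)(\theta\cdot y)$. It contributes nothing to $G$, because linear functions $f$ generate rotations. Thus (10)–(12) prove (1).

### 3.2. The macroscopic scale

For $u<d$, the kernel $r^{-u}$ acts on spherical harmonics of degree $j$ with eigenvalue
$$A_u\frac{(u/2)_j}{(d-u/2)_j},\qquad A_u=2^{d-u-1}\frac{\Gamma(\frac{d+1}2)\Gamma(\frac{d-u}2)}{\sqrt\pi\,\Gamma(d-\frac u2)}.\tag{13}$$
Here $(\cdot)_j$ is the rising factorial. See [MM, §2] for $u>0$; the formula extends to $u\le0$ by analyticity. Let $Z_j(x,y)$ be the kernel of the projection onto degree $j$ in $L^2(\sigma)$.

**Lemma 6.** $W_1\to0$ as $N\to\infty$, uniformly over stable configurations.

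*Proof.* Let $\mu_\infty$ be a weak limit of the measures $\mu$ along stable configurations with $N\to\infty$. For $A>0$ the kernel $\min(H_t,A)$ is continuous. By (1), its integral against $\mu\otimes\mu$ is at most $A/N$. Hence $\iint H_t\,d\mu_\infty d\mu_\infty\le0$. In particular $\iint r^{-t}d\mu_\infty d\mu_\infty<\infty$.

By (13), the eigenvalues of $H_t$ are $h_0=0$ and
$$h_j=(d-t)A_t\,\frac{(t/2)_{j-1}}{(d-t/2)_{j+1}}\,j(j+d-1)>0\qquad(j\ge1).$$
We claim that
$$\iint H_t\,d\mu_\infty d\mu_\infty=\sum_jh_j\iint Z_j\,d\mu_\infty d\mu_\infty.$$
To see this, treat $u=t$ and $u=t-2$ separately, and replace $r^{-u}$ by $(2-2\rho\,x\cdot y)^{-u/2}$ with $\rho<1$. Its nonconstant Taylor coefficients in $x\cdot y$ have one sign, and each power of $x\cdot y$ has nonnegative eigenvalues. So we may let $\rho\uparrow1$, using dominated convergence on the left and monotone convergence on the right.

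All terms of the series are nonnegative, so all vanish, and $\mu_\infty=\sigma$. The test functions defining $W_1$ are precompact in $C(S)$, and the lemma follows. ∎

### 3.3. Localization

**Proposition 7.** There is a power of two $\Lambda$ such that $e(L)\lesssim Y(L)$ for $\Lambda\eta\le L\le1$.

*Proof.* By (12),
$$\Psi(h):=c_\xi\int_{|\theta|>1}\frac{\cos(\theta\cdot h)}{|\theta|^{d+3+\xi}}\,d\theta=|h|^{2+\xi}+\Psi_0(h),$$
with $\Psi_0$ smooth. Take
$$\mathcal C=\chi_o(x)\chi_o(y)L^{2+\xi}\Psi\Big(\frac{x-y}L\Big)=c_\xi\int_{|\theta|>1/L}\mathcal C_\theta\,\frac{d\theta}{|\theta|^{d+3+\xi}},$$
where $\mathcal C_\theta=\chi_o(x)\chi_o(y)\cos(\theta\cdot(x-y))$.

For $\mathcal C_\theta$, both $Q$ and $\beta$ are $O_L(|\theta|^2)$, because the oscillation disappears on the diagonal. The corresponding fields satisfy $|\nabla^kv_\iota|\le C_L|\theta|^{k+1}$ for $k\le2$. These two facts give
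$$|G[\mathcal C_\theta]|\le C_L|\theta|^2r^{-s-2}\min(1,|\theta|^2r^2).$$
The integral of this bound against $|\theta|^{-d-3-\xi}d\theta$ is $O_L(r^{-t})$, which is integrable on $S$. So Fubini's theorem and (10) give
$$\langle G[\mathcal C]\rangle\le0.\tag{14}$$

We now compute $G[\mathcal C]$, with constants independent of $L$.

The part $\chi_o\chi_or^{2+\xi}$ has $Q(x,x)=0$. By (11) and the product rule, it contributes
$$c_1\chi_o(x)\chi_o(y)r^{-t}+\mathcal O(L^{-1}r^{1-t}),\qquad c_1=2(2+\xi)(d-1)(d-t)>0.$$
This contribution is supported in $B(o,4L)^2$.

The part containing $\Psi_0$ has a smooth $Q$ with $|\nabla^kQ|\lesssim L^{\xi-k}$. The first bracket in (9) is a mixed second difference and vanishes to second order on the diagonal. The second bracket vanishes to first order. So this part contributes $\mathcal O(L^{\xi-2}r^{-s})$ for $r\le32L$. For $x\in B(o,4L)$ and $r\ge16L$, it contributes $-Q(x,x):\nabla^2K-\beta(x)\cdot\nabla K$.

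Consequently,
$$L^tG[\mathcal C]=c_1L^t\chi_o(x)\chi_o(y)r^{-t}+F,$$
where $F$ satisfies the hypotheses of Lemma 4 with $u=\max(s,t-1)<t$. Combining (14) with Lemmas 4 and 5,
$$e(L)\lesssim\sum_{\eta\le\lambda\le L}\Big(\frac\lambda L\Big)^{b+t-u}q_\lambda(L)+\Big(\frac\eta L\Big)^{b+t-u}p(L)+Y(L).$$
Suppose $\eta\le L/\Lambda$. The $p(L)$ term and the terms with $\lambda\le L/\Lambda$ total $O(\Lambda^{u-t}e(L))$. Fix $\Lambda$ large enough to absorb them on the left. The remaining terms are at most $C_\Lambda W_L^2$, by (2) and (3). ∎

## 4. Consequences of force balance

We use the standard localization estimate for spherical multipliers [DX, §2.6]. Let $g$ range over a bounded subset of $C^\infty(\mathbb R)$, with supports in $[\frac12,2]$. Then, for every $k$,
$$\Big|\nabla_x^k\sum_jg(Rj)Z_j(x,y)\Big|\le C_kR^{-d-k}(1+r/R)^{-d-1}.\tag{15}$$

Choose a smooth $\varphi$ supported in $[\frac12,2]$ with $\sum_R\varphi(Rj)^2=1$ for $j\ge1$. Let $P_R$ be the operator with kernel $P_R(x,y)=\sum_j\varphi(Rj)Z_j(x,y)$. Put $U_R=\|P_R\nu\|_\infty$.

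An *$R$-field* is a smooth tangent field, supported in a cap of radius $2R$, with $|\nabla^kv|\le R^{1-k}$ for $k\le2m+2$.

**Lemma 8.** We have
$$W_L\lesssim\sum_R\min\{1,(R/L)^m\}\,U_R,\tag{16}$$
$$U_R\lesssim(L/R)^d(1+W_L)\qquad(R\le L),\tag{17}$$
$$U_R\lesssim R^{s-2d}\sup\{|\langle\mathcal L_vK\rangle|:v\text{ an }R\text{-field}\}.\tag{18}$$

*Proof.* Let $\phi$ be a test function at scale $L$. Since $\nu(S)=0$, we have $\int\phi\,d\nu=\sum_R\int P_R\phi\,P_R\nu\,d\sigma$. Apply (15) to the multipliers $\varphi(Rj)$ and $\varphi(Rj)[R^2j(j+d-1)]^{-m/2}$. This gives
$$\|P_R\phi\|_1\lesssim\min\{\|\phi\|_1,\ R^m\|\Delta^{m/2}\phi\|_1\}\lesssim L^d\min\{1,(R/L)^m\},$$
which proves (16). For (17), cover $S$ by caps of radius $L$ and use (15) and (2).

By (7) and (8), every smooth tangent field satisfies
$$\langle\mathcal L_vK\rangle=2\int\mathcal K(\operatorname{div}v)\,d\nu.$$
By (13), taking a limit if $s=0$, the eigenvalues of $\mathcal K$ for $j\ge1$ are $\kappa_j=c\,\Gamma(j+s/2)/\Gamma(j+d-s/2)$ with $c>0$. The function $1/\kappa_j$ is smooth for real $j\ge\frac12$. By Stirling's expansion, its $k$-th derivative is $O(j^{a-k})$.

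Fix $o\in S$ and set
$$v(x)=-\nabla_x\sum_{j\ge1}\frac{\varphi(Rj)}{\kappa_j\,j(j+d-1)}Z_j(x,o).$$
Then $\mathcal K(\operatorname{div}v)=P_R(\cdot,o)$, so $\langle\mathcal L_vK\rangle=2P_R\nu(o)$. By (15),
$$|\nabla^kv|\lesssim R^{s-2d}R^{1-k}(1+|x-o|/R)^{-d-1}.$$
Thus $v=\sum_z\zeta_{R,z}v$ is a combination of $R$-fields whose coefficients have absolute sum $O(R^{s-2d})$. This proves (18). ∎

**Proposition 9.** For $\Lambda\eta\le L\le1$,
$$M(L)\le C_1\big((\eta/L)^b+M(L)^2\big).$$

*Proof.* We bound $U_R$ in three ranges.

*The range $R\ge L$.* For an $R$-field $v$, the kernel $R^s\mathcal L_vK=R^s(v(x)-v(y))\cdot\nabla K$ satisfies the hypotheses of Lemma 4 at scale $R$, with $u=s$. By (18),
$$U_R\lesssim\sum_{\eta\le\lambda\le R}(\lambda/R)^aq_\lambda(R)+(\eta/R)^a(1+W_R+p(R))+M(R)^2.$$
By (3) and the definitions,

* $q_\lambda(R)\lesssim(L/\lambda)^be(L)$ for $\lambda\le L$;
* $q_\lambda(R)\lesssim(L/\lambda)^{2a}M(L)^2$ for $\lambda>L$;
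* $p(R)\lesssim(L/\eta)^be(L)$;
* $W_R\le M(R)\le(L/R)^aM(L)$.

Since $a>b>0$, summing and using Proposition 7 gives
$$U_R\lesssim(L/R)^aY(L)\qquad(\Lambda\eta\le L\le R).\tag{19}$$

*The range $\Lambda\eta\le R<L$.* For $R\le\lambda\le L$, (3) gives $W_\lambda^2\le(L/\lambda)^{d+b}e(L)$. Hence $Y(R)\lesssim(L/R)^{2a+2d}Y(L)$. Applying (19) with both scales equal to $R$,
$$U_R\lesssim(L/R)^{2a+2d}Y(L).$$

*The range $R<\Lambda\eta$.* Here we use (17).

Insert these bounds in (16) at a scale $L'\ge L$. Since $m>2a+2d$,
$$W_{L'}\lesssim(L/L')^aY(L)+(L/L')^m\big[Y(L)+(\eta/L)^{m-d}(1+W_L)\big]\lesssim(L/L')^aY(L).$$
Multiply by $(L'/L)^a$ and maximize over $L'$. ∎

## 5. Proof of Theorem 1 and Corollary 3

**Induction on scales, and (b).** By (2), $M(L/2)\le C_2M(L)$ for some $C_2\ge1$. Put $\delta_0=1/(2C_1C_2)$. Choose a power of two $\Lambda'\ge\Lambda$ with $2C_1\Lambda'^{-b}\le\delta_0$. By Lemma 6 there is $N_0$ such that $M(1)=W_1\le\delta_0$ and $\Lambda'\eta\le1$ whenever $N\ge N_0$.

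Let $N\ge N_0$. Suppose that $M(2L)\le\delta_0$ and $L\ge\Lambda'\eta$. Then $C_1M(L)\le\frac12$, so Proposition 9 gives
$$M(L)\le2C_1(\eta/L)^b\le\delta_0.$$
By induction, $M(\Lambda'\eta)\le\delta_0$. Hence $M(\eta)\lesssim1$, that is,
$$W_\lambda\lesssim(\eta/\lambda)^a\qquad(\eta\le\lambda\le1).\tag{20}$$
For $N<N_0$, (20) is trivial. Since $NL^d(\eta/L)^a\asymp(NL^d)^{s/d}$, this proves (b).

**Proof of (a).** For $N\ge N_0$, Proposition 7 gives $e(\Lambda'\eta)\lesssim1$, and hence $p(\Lambda'\eta)\lesssim1$. Since $t>0$, every pair satisfies $|x_i-x_j|\gtrsim\eta$. For $N<N_0$, separation follows from (1), which implies $\sum_{i\ne j}|x_i-x_j|^{-t}\lesssim N^2$.

If a cap of radius $\lambda\ge\eta$ contains no point of $X$, then $W_\lambda\gtrsim1$. By (20), $\lambda\lesssim\eta$.

**Proof of (c).** Put $I=\iint K\,d\sigma\,d\sigma$, so that $E(X)=N^2(I+\langle K\rangle)$. The function
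$$h(r)=\int_r^\infty\rho^{-s-1}[\vartheta(\rho)-\vartheta(2\rho)]\,d\rho$$
is smooth, constant on $[0,1]$, and zero on $[4,\infty)$. Comparing derivatives,
$$K(r)=c_0+\sum_\lambda\lambda^{-s}h(r/\lambda)\qquad(0<r\le2).$$
For $\lambda\ge\eta$, (4) and (20) give
$$\langle h(r/\lambda)\rangle=-h(0)/N+O(\lambda^d(\eta/\lambda)^{2a}).$$
For $\lambda<\eta$, separation gives $\langle h(r/\lambda)\rangle=O(\lambda^d)$. Also $\langle1\rangle=-1/N$, and $c_0+h(0)\sum_{\lambda\ge\eta}\lambda^{-s}=K(\eta)+O(\eta^{-s})$. Summing,
$$E(X)=IN^2-NK(N^{-1/d})+O(N^{1+s/d}).\tag{21}$$
This holds for every stable configuration, including a global minimizer. So (c) follows.

**Proof of (d).** By passing to the complement, we may assume that $B$ is at most a hemisphere. Let $\rho$ be its radius. By (a), we may assume $\rho\ge4\eta$.

For $\eta\le\lambda\le\rho$, take $\phi_\lambda$ equal to $1$ on $B$, zero outside the $\lambda$-neighbourhood of $B$, and with $|\nabla^k\phi_\lambda|\lesssim\lambda^{-k}$. The support of $\phi_\lambda-\phi_{2\lambda}$ is covered by $O((\rho/\lambda)^{d-1})$ caps of radius $\lambda$. By separation, $|\int(\phi_\eta-1_B)\,d\nu|\lesssim\rho^{d-1}\eta$. Telescoping,
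$$|\nu(B)|\lesssim\rho^{d-1}\Big(\eta+\sum_{\eta\le\lambda\le\rho}\lambda W_\lambda\Big).\tag{22}$$
Inserting (20) gives the three cases $a>1$, $a=1$ and $a<1$. ∎

**Proof of Corollary 3.** This is the standard saddle-avoidance argument. For $s\ge0$, the energy is real-analytic with compact sublevel sets on the space of distinct $N$-tuples. By Łojasiewicz's theorem [Ło], each gradient trajectory converges to a critical point.

At an unstable critical point, the derivative of the time-one map has an eigenvalue greater than $1$. The centre-stable manifold theorem [Sh, Theorem III.7] gives a neighbourhood such that the points whose forward orbits stay in it lie on a submanifold of positive codimension. Countably many such neighbourhoods cover the unstable critical points.

A trajectory converging to an unstable point therefore lies on one of countably many null sets at some integer time. The flow maps are diffeomorphisms onto their images, so the initial data of these trajectories form a null set. All other trajectories have stable limits, and Theorem 1 applies. ∎

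## 6. Proof of Theorem 2

Let $0<s<d$ and let $X$ be a global minimizer. We show that its local stress is asymptotically a constant multiple of the identity, which improves the bound in (18).

Fix a scale $R$ with $T=R/\eta$ larger than a suitable constant. Choose a scale $\ell\asymp\eta T^{1/2}$, and put
$$\rho=\eta T^{3/4},\qquad \delta=T^{-\min(1,a)/4},\qquad K^\ell=K\vartheta(r/\ell).$$

### Step 1. Deformed copies of $X$

Consider the fields $x\mapsto(x\cdot k)Ax$, with $A$ antisymmetric and $Ak=0$. They are tangent and divergence-free, and they span a finite-dimensional space. Let $(v_\alpha)$ be a basis of this space, with flows $\Phi^\alpha_\tau$.

At every $o\in S$, the tensors $\operatorname{sym}\nabla v_\alpha$ span the traceless symmetric tensors. Indeed, for orthonormal tangent vectors $k,k'$, the choice $Ax=(o\cdot x)k'-(k'\cdot x)o$ gives the derivative $k'\otimes k$ at $o$.

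A *copy* is a set $X'=O\Phi^\alpha_\tau X$, with $O$ a rotation and $|\tau|\le1$. These maps preserve $\sigma$ and are uniformly smooth. So all copies satisfy separation and (20), with uniform constants. Write $\nu_{X'}$ and $\langle\cdot\rangle_{X'}$ for the corresponding objects, and define the local energy
$$\mathcal F_{X'}(f)=\langle f(x)K^\ell\rangle_{X'}.$$

Suppose $F=\mathcal O(r^{-s})$ is supported where $x\in\Omega$ and $r\lesssim\ell$. Let $\Omega^+$ be the $\ell$-neighbourhood of $\Omega$. Then (4), (5), (20) and separation give
$$|\langle F_\lambda\rangle_{X'}|\lesssim(\eta/\lambda)^a\eta^a\sigma(\Omega^+),\qquad |\langle F\rangle_{X'}|\lesssim\eta^a\sigma(\Omega^+).\tag{23}$$

The second bound also holds for $|\iint F\,d\nu\,d\nu_{OX'}|$ on average over rotations $O$ within distance $\eta$ of the identity. The only new terms are the close pairs in $X\times OX'$. For each of these, the average of $|x-Oy|^{-s}$ is $O(\eta^{-s})$, because $s<d$.

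### Step 2. Two consequences of minimality

Let $K_*=K-I$. Let $E_*$ be the energy with kernel $K_*$, and let $\mathcal E_n$ be its minimum over $n$ points. Adding a uniformly random point shows that $\mathcal E_{n+1}\le\mathcal E_n\le0$. Choosing a random subset shows that $\mathcal E_n\ge\frac{n(n-1)}{N(N-1)}\mathcal E_N$ for $n\ge N$. By (21), $\mathcal E_N\ge-CN^{1+s/d}$. Therefore every set $\tilde X$ of at most $2N$ points satisfies
$$E_*(\tilde X)\ge E_*(X)-CN^{s/d}\,|\#\tilde X-N|.\tag{24}$$

Next let $J=K_*-K^\ell$ and $\Theta(x)=\int J\,d\nu(y)$. We claim that
$$|\nabla^k\Theta|\lesssim\eta^a\ell^{-k}\log T\qquad(0\le k\le m).\tag{25}$$
By (20), each piece $K_\lambda$ from (5) contributes $O(\eta^a\lambda^{-k})$. Summing over $\lambda>\ell$ proves (25) for $k\ge1$.

For $k=0$, put $V(x)=N^{-1}\sum_{x_j\ne x}K_*(|x-x_j|)$. Moving $x_i$ to a uniformly random position shows that $V(x_i)\le0$ for all $i$. Some $i$ has $V(x_i)\ge\mathcal E_N/N^2$. Moving that point to $x$ shows that $V(x)\ge-C\eta^a$ for all $x\notin X$.

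If $x\in X$, or if $\operatorname{dist}(x,X)\ge c\eta$, then summing the pieces $\lambda\le\ell$ and using separation gives $|V(x)-\Theta(x)|\lesssim\eta^a\log T$. By Theorem 1(a), every point of $S$ is within $O(\eta)$ of a point of each of these two kinds. The gradient bound now gives (25) for $k=0$.

### Step 3. Gluing by random thinning

Let $\psi=\psi_z$ be radial about $z$, with a profile independent of $z$ and values in $[0,1]$. We require that $\psi=1$ on $B(z,\rho)$, that $\psi=0$ outside $B(z,\rho+\ell)$, and that $|\nabla^k\psi|\lesssim\ell^{-k}$. We claim that, for every copy $X'$,
$$\mathcal F_X(\psi)\le\mathcal F_{X'}(\psi)+C\delta\eta^a\rho^d.\tag{26}$$

Take a random small rotation $O$ as in Step 1. Almost surely $X$ and $OX'$ are disjoint. Form $\tilde X$ by keeping each $x\in X$ with probability $1-\psi(x)$ and each $y\in OX'$ with probability $\psi(y)$, all independently. Put $\omega=\psi(\nu_{OX'}-\nu)$. Since $K_*$ has zero marginals, the expectation given $O$ is
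$$\mathbb E\,E_*(\tilde X)=N^2\iint_{x\ne y}K_*\,d(\nu+\omega)\,d(\nu+\omega).$$
By (20) at scale $\ell$, $|\omega(S)|\lesssim\rho^d(\eta/\ell)^a$. The variance of $\#\tilde X$ is $O(N\rho^d)$. Hence $\mathbb E|\#\tilde X-N|\lesssim\delta N\rho^d$, and (24) gives
$$\iint_{x\ne y}(J+K^\ell)\,\big[d(\nu+\omega)^{\otimes2}-d\nu^{\otimes2}\big]\ge-C\delta\eta^a\rho^d.\tag{27}$$

With the diagonal included, the $J$ part equals $2\int\Theta\,d\omega+\iint J\,d\omega\,d\omega$. Partition at scale $\ell$, and use (20), (25) and $|\nabla^kJ|\lesssim(r+\ell)^{-s}\ell^{-k}$. This gives
$$\Big|\int\Theta\,d\omega\Big|\lesssim\eta^a\rho^d(\eta/\ell)^a\log T,\qquad \Big|\iint J\,d\omega\,d\omega\Big|\lesssim(\eta/\ell)^{2a}\rho^{d+a}.$$
Since $J=-I$ on the diagonal, removing the diagonal costs $O(N^{-1}(|\omega(S)|+\rho^{d-1}\ell))$. All three quantities are $O(\delta\eta^a\rho^d)$.

The $K^\ell$ part equals $\mathcal F_{OX'}(\psi)-\mathcal F_X(\psi)$, plus signed integrals of $(1-\psi(x))\psi(y)K^\ell$ against products of $\nu$ and $\nu_{OX'}$. This last kernel is supported within $O(\ell)$ of $\partial B(z,\rho)$. So is $\psi\circ O-\psi$, and $\mathcal F_{OX'}(\psi)=\mathcal F_{X'}(\psi\circ O)$. By Step 1, the average over $O$ of the $K^\ell$ part is
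$$\mathcal F_{X'}(\psi)-\mathcal F_X(\psi)+O(\eta^a\rho^{d-1}\ell).$$
Since $\ell/\rho\lesssim\delta$, averaging (27) proves (26).

### Step 4. Constant energy density and isotropic stress

Call $f$ an *$R$-bump* if it is supported in a cap of radius $O(R)$ and $|\nabla^kf|\lesssim R^{-k}$ for $k\le2m+1$.

For an $R$-bump $f\ge0$, integrate (26) against $f(z)\,d\sigma(z)/\int\psi\,d\sigma$. This replaces $\psi$ by a radial average $\tilde f$ of $f$ at scale $\rho$. Radial averaging commutes with rotations, so $|\nabla^k(\tilde f-f)|\lesssim(\rho/R)R^{-k}$ for $k\le2m$. Since $\rho/R\le\delta$, (23) gives
$$\mathcal F_X(f)\le\mathcal F_{X'}(f)+C\delta\eta^aR^d.\tag{28}$$

Apply this to $(f,OX)$ and to $(f\circ O,O^{-1}X)$, and average over all rotations $O$. We obtain
$$\mathcal F_X(f)=\mathcal F_X(1)\int f\,d\sigma+O(\delta\eta^aR^d).\tag{29}$$

Now let $g(\tau)=\langle f(x)K^\ell(|\Phi^\alpha_\tau x-\Phi^\alpha_\tau y|)\rangle$. Apply (28) to $X'=\Phi^\alpha_\tau X$ and $f\circ\Phi^\alpha_{-\tau}$. This function has the same integral as $f$, so (29) gives
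$$g(\tau)\ge g(0)-C\delta\eta^aR^d\qquad(|\tau|\le1).$$
By (23), $|g''|\lesssim\eta^aR^d$. Taking $\tau=\pm\delta^{1/2}$ yields
$$|\langle f(x)\mathcal L_{v_\alpha}K^\ell\rangle|=|g'(0)|\lesssim\delta^{1/2}\eta^aR^d.\tag{30}$$
Every $R$-bump is a difference of two nonnegative ones. So (29) and (30) hold for all $R$-bumps.

### Step 5. Conclusion

Let $v$ be an $R$-field. By the spanning property in Step 1 and a smooth choice of right inverse, there are $R$-bumps $f_\alpha$ with
$$\operatorname{sym}\nabla v=\tfrac1d(\operatorname{div}v)\,\mathrm{Id}+\sum_\alpha f_\alpha\operatorname{sym}\nabla v_\alpha.$$
We have $\mathcal L_vK=-r^{-s-2}(x-y)\cdot(v(x)-v(y))$. So Taylor expansion at $x$ gives
$$\vartheta(r/\ell)\mathcal L_vK=-\frac sd(\operatorname{div}v)(x)K^\ell+\sum_\alpha f_\alpha(x)\vartheta(r/\ell)\mathcal L_{v_\alpha}K+\mathcal O\Big(\frac\ell Rr^{-s}\Big).$$
Apply $\langle\cdot\rangle$ to the three terms on the right.

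* The first gives $O(\delta\eta^aR^d)$ by (29), since $\int\operatorname{div}v\,d\sigma=0$.
* In the second, $\vartheta(r/\ell)\mathcal L_{v_\alpha}K$ differs from $\mathcal L_{v_\alpha}K^\ell$ by an $\mathcal O(r^{-s})$ kernel supported where $r\asymp\ell$. By (23) and (30), this term gives $O(\delta^{1/2}\eta^aR^d)$.
* The third gives $O(\delta\eta^aR^d)$ by (23).

The remaining pieces $(\mathcal L_vK)_\lambda$, with $\lambda>\ell$, are bounded in the proof of Lemma 4. By (20) they total $O((\eta/\ell)^a\eta^aR^d)$. Thus $|\langle\mathcal L_vK\rangle|\lesssim\delta^{1/2}\eta^aR^d$, and (18) gives
$$U_R\lesssim(\eta/R)^{a+\varepsilon}.$$

For the remaining scales $R\lesssim\eta$, (17) and (20) give $U_R\lesssim(\eta/R)^d$. Inserting both bounds in (16),
$$W_L\lesssim(\eta/L)^{a+\varepsilon}\qquad(\eta\le L\le1).$$
This is the improved form of (b). If $a>8/9$, then $a+\varepsilon>1$, and (22) gives $|\nu(B)|\lesssim\eta$ for every cap $B$. ∎
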